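\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\msg}{\mathsf{msg}}
\newcommand{\ins}{\mathsf{in}}
\newcommand{\out}{\mathsf{out}}

\title{Optimal Lower Bounds for Connectivity\\ in a Constant Number of Broadcast Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the broadcast congested clique, each of $n$ vertices knows its own neighborhood and broadcasts $b$ bits per round. We prove that deciding connectivity in $r$ rounds requires $b\ge \log^3 n/2^{O(r)}$, even with public randomness and constant error. This has two consequences:
\begin{itemize}
\item For every constant number of rounds the optimal bandwidth is $\Theta(\log^3 n)$, which the AGM sketch \cite{AGM12} already achieves in one round.
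\item With the standard bandwidth $O(\log n)$, connectivity requires $\Omega(\log\log n)$ rounds.
\end{itemize}
The bound $\Omega(\log^3 n)$ was known only for one round \cite{NY19,Yu21}. Even a two-round randomized algorithm with bandwidth $O(\log n)$ had not been ruled out.
\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose the $n$ vertices of an undirected graph want to know whether it is connected. Each vertex knows only the names of its neighbors. In each round, all vertices simultaneously broadcast $b$ bits to everyone. This model is the \emph{broadcast congested clique}, and $b$ is its \emph{bandwidth}. With $b=O(\log n)$ there is an easy solution in $O(\log n)$ rounds. Everyone keeps track of the components formed by the edges announced so far, and each vertex announces an edge leaving its component if it has one. The number of unfinished components halves in each round. The best known algorithm, due to Jurdzi\'nski and Nowicki \cite{JN17}, improves this to $O(\log n/\log\log n)$ rounds.

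Could a constant number of rounds suffice? There are two reasons to hope so. If a vertex may send different $O(\log n)$-bit messages to different recipients, then $O(1)$ rounds do suffice \cite{JN18}. And with broadcast alone, the sketch of Ahn, Guha and McGregor \cite{AGM12} uses public randomness to finish in a single round with $b=O(\log^3 n)$. Nelson and Yu \cite{NY19} proved this bandwidth optimal for computing a spanning forest in one round, and Yu \cite{Yu21} did the same for connectivity. However, the sketch spends one logarithmic factor on guessing the size of a cut and another on repetitions. Both look like costs that interaction could remove.

Little was known about two or more rounds. Pai and Pemmaraju \cite{PP20} proved that $\Omega(\log n/b)$ rounds are needed for deterministic connectivity and for randomized computation of connected components. Zhang's recent two-party lower bound \cite{Zha26} implies $b=\Omega(\log n)$ for randomized connectivity in constantly many rounds. As observed in \cite{PP20}, arguments that measure communication across a cut cannot go further, since two parties can decide connectivity with $O(n\log n)$ bits. The polynomial lower bounds of Robinson and Tan \cite{RT26} concern one round and tiny error. It thus remained open whether any super-constant round lower bound holds at bandwidth $O(\log n)$.

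\paragraph{Our Contribution I.} Every public-coin $r$-round protocol for connectivity with error $1/3$ has bandwidth at least $\log^3 n/C^r$, where $C$ is an absolute constant. Hence constantly many rounds improve on the AGM sketch by at most a constant factor.

\paragraph{Our Contribution II.} It follows that for every fixed $\epsilon>0$, bandwidth $O(\log^{3-\epsilon}n)$ forces $\Omega(\log\log n)$ rounds. In particular, connectivity has no constant-round algorithm in the standard broadcast congested clique.

\bigskip

Both conclusions also hold for connected components, spanning forest and minimum spanning forest, even if each vertex only outputs its own part of the solution. Indeed, one more round, in which each vertex announces its component label or its degree in the forest, decides connectivity.

The exact round complexity at bandwidth $O(\log n)$ remains open, between $\Omega(\log\log n)$ and $O(\log n/\log\log n)$. We also note that our bound is on the maximum message length, whereas the one-round bounds of \cite{NY19,Yu21} hold for the average length.

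Section~\ref{sec:overview} explains the ideas. Section~\ref{sec:lb} proves the lower bound from a lemma about the message of a single vertex, and Appendix~\ref{app:switch} proves that lemma.

\section{Proof Overview}\label{sec:overview}

We build on the way Nelson and Yu \cite{NY19} embed the communication problem \emph{universal relation} in a graph. Give a vertex many leaves as neighbors, together with an unknown number of neighbors in a small shared pool. Under random names, the vertex cannot tell its leaves from its pool neighbors. If its message has $o(\log^3 n)$ bits, then with probability $1/\mathrm{poly}(n)$ the message fails to identify a pool neighbor, even to someone who knows the leaves \cite{KNPWWY17}. The pool vertices see these edges too, but they are too few to say much about a typical one. Yu \cite{Yu21} showed that it is just as hard to decide which of two pools the vertex is attached to.

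These instances are easy in a few rounds, because leaves identify themselves in the first. We use the rare failures for another purpose: they supply noise that makes the first round useless to the rest of the graph.

\subsection{Hiding a graph for one round}

Let $H$ be any graph on $N$ vertices. We replace each of its vertices by a gadget of size $\mathrm{poly}(N)$, in which one vertex, the \emph{root}, carries the edges of $H$. We want the first-round transcript to be nearly independent of $H$.

It is not enough to give the root many decoy neighbors inside its gadget. Adding up linear sketches over the gadget cancels all internal edges and leaves a sketch of the edges of $H$. So we must hide which vertices belong to the gadget. To this end the gadget has a pool and many \emph{children}, each with its own leaves. A child is attached either to the gadget's pool or to a global pool called the \emph{sink}. In the first case it may also be adjacent to the root.

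We show that a $1/\mathrm{poly}(N)$ fraction of the children behave as if they were controlled by two independent bits $g$ and $y$, as follows.
\begin{center}
\begin{tabular}{ll}
the messages of the child and its leaves & depend only on $y$;\\
the edges from the child to the gadget's pool & depend only on $g$;\\
the child is adjacent to the root & exactly when $g=y=1$.
\end{tabular}
\end{center}
In the analysis we may take $y=1$ to be rare. The pool does not know which children have $y=1$, so its messages say almost nothing about their bits $g$. The root therefore has many potential neighbors whose presence is hidden. It cannot tell them from its neighbors in $H$, so those are hidden as well.

The sink does see information about both bits. We deal with it by letting many independent instances share one sink, only one of which matters.

\subsection{Postponing the first round}

Round elimination arguments for broadcast models \cite{ANRW15,AKZ22} hide an instance among many, sample the first round publicly, and simulate the remaining rounds. They give polynomial bandwidth bounds for matching and independent set. For connectivity, the AGM sketch limits what can be expected. In our instance the noise is discovered in later rounds, and the first-round messages then become informative after all.

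We therefore charge the first round to the second. The vertices of $H$ publicly sample a first-round transcript. Each of them finds a gadget consistent with that transcript and with its true neighborhood, and names it by its position in a public list of samples. If first-round messages have $\beta$ bits, this costs $\beta+O(\log N)$ bits, which are sent along with the second-round message. Naming a sample in this way is standard rejection sampling (see \cite{HJMR10}). Moving a compressed message to a later round is similar in spirit to the message switching of \cite{CR04}.

Each step removes one round and shrinks the graph polynomially. We can continue as long as the accumulated first message is shorter than $\log^3 N$.

\section{Multi-Round Lower Bound}\label{sec:lb}

The input graph has vertex set $[n]$. In a \emph{$(b_1,\ldots,b_r)$-protocol}, every vertex broadcasts $b_t$ bits in round $t$. Its message depends on its name, the set of names of its neighbors, the public random string and all messages of earlier rounds. A referee computes the output from the transcript and the random string. The \emph{error} is the largest probability of a wrong output over all graphs. We allow $r=0$, in which case the error for connectivity is at least $1/2$. Logarithms are in base $2$.

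\begin{theorem}\label{thm:main}
There is a constant $C$ such that for all $n\ge2$ and $r\ge 1$, every $r$-round $(b,\ldots,b)$-protocol for connectivity with error at most $1/3$ has $b\ge \log^3 n/C^r$.
\end{theorem}

The theorem follows by iterating the next lemma.

\begin{lemma}\label{lem:elim}
Let $N=2^\ell$ for a sufficiently large integer $\ell$, and let $n\ge N^{600}$ and $\beta\le\ell^3$. Suppose connectivity on $n$ vertices has a $(\beta,b_2,\ldots,b_r)$-protocol with error $\epsilon$. Then connectivity on $N$ vertices has an $(r-1)$-round protocol with error $\epsilon+O(1/N)$. If $r\ge2$, it is a $(\beta+b_2+2\ell,b_3,\ldots,b_r)$-protocol.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly $b\ge1$. Suppose $b<\log^3n/C^r$, so that $\log n>C^{r/3}$. Put $\ell=\lfloor \log n/600^r\rfloor$. If $C$ is large enough, then $\ell$ exceeds any prescribed constant, and
\[
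rb+\log n\le \left(\frac{r}{C^r}+\frac1{C^{2r/3}}\right)\log^3 n\le\frac{\log^3n}{8\cdot600^{3r}}\le\ell^3 .
\]
For $t=1,\ldots,r$ in turn, apply Lemma~\ref{lem:elim} with parameter $\ell_t=600^{r-t}\ell$. Before each application the first message has at most $rb+2\sum_t\ell_t\le rb+\log n\le\ell^3$ bits, so the lemma applies. We end with a zero-round protocol whose error is $1/3+O(\sum_t2^{-\ell_t})<1/2$, a contradiction.
\end{proof}

From now on $N,\ell,n,\beta$ are as in Lemma~\ref{lem:elim}. We fix the following parameters, without trying to optimize them:
\[
s=N^6,\qquad m=N^{67},\qquad K=N^{205},\qquad R=N^{76},\qquad \gamma=N^{-116},\qquad \rho=N^{-78}.
\]
Note that $\beta\le N$, so $sm$ vertices together send at most $k:=N^{74}$ bits in the first round.

Distance between distributions means total variation distance. We use three standard facts.
\begin{itemize}
\item[(F1)] If $I(A;B\mid Z)\le\eta$, then resampling $A$ from its distribution given $Z$ changes the joint distribution of $(A,B,Z)$ by at most $\sqrt\eta$ (Pinsker's inequality).
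\item[(F2)] If $A_1,\ldots,A_t$ are independent given $Z$, and $W$ has $d$ bits, then $\sum_jI(W;A_j\mid Z)\le d$.
\item[(F3)] Suppose two experiments sample the same variables in the same order. Their distance is at most the sum, over the steps, of the expected distance between their conditional distributions for that step. All expectations may be taken in the first experiment.
\end{itemize}

\subsection{The hard instance}\label{sec:instance}

\paragraph{Neighborhood of a child.} A child has $s$ neighbors, one in each \emph{slot} $j\in[s]$. Let $\mu_\tau$ be the distribution of a set $T\subseteq[s]$ that contains each slot independently with probability $1-2^{-\tau/\ell}$. Let $\mu$ be the uniform mixture of $\mu_0,\ldots,\mu_{\ell^2-1}$. A \emph{shape} is a pair $(T,i)$ with $i\in[s]\setminus T$ and $|T|\le s-2$. A random shape is obtained by drawing $T\sim\mu$ and a uniform $i\in[s]$, conditioned on $(T,i)$ being a shape. For a shape we write
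\[
T_0=T\cup\{i\},\qquad T_1=T .
\]
Let $\nu$ be the distribution of $(\omega,p)$, where $\omega=(T,i,x)$ consists of a random shape and a uniform $x\in[n]^s$, and $p\in[m]^s$ is a uniform \emph{pointer}, all independent.

Given $u\in[n]$, arrays $P,Q\in[n]^{s\times m}$ and a bit $y$, define two tuples in $[n]^s$ by
\[
\ins_y(\omega,p)_j=\begin{cases}x_j&j\in T_y,\\ u& j=i\text{ and }y=1,\\ P_{j,p_j}&j\notin T_0,\end{cases}
\qquad\qquad
\out_y(\omega,p)_j=\begin{cases}x_j&j\in T_y,\\ Q_{j,p_j}&j\notin T_y.\end{cases}
\]
In the graph, $x$ will hold the names of the child's leaves, $u$ the name of its root, $P$ the names of its pool, and $Q$ the names of the sink.

\paragraph{The graph.} We build a random graph $G$ from graphs $H_1,\ldots,H_R$ on $[N]$ and an index $a^*\in[R]$.
\begin{enumerate}
\item There is a \emph{hub}, adjacent to all vertices of an $s\times m$ array called the \emph{sink}.
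\item For each $(a,v)\in[R]\times[N]$ there is a gadget. It has a \emph{root}, an $s\times m$ array of vertices called its \emph{pool}, and a \emph{port} adjacent to the root and the whole pool. It also has $K$ \emph{children}, each with $s$ \emph{leaves} indexed by $[s]$.
\item Every vertex above gets an independent uniform \emph{label} in $[n]$.
\item Each child independently gets a \emph{state} $(\omega,p,g,y)$. Here $(\omega,p)\sim\nu$, with $x$ being the labels of its leaves, and $g,y$ are independent uniform bits. The child is joined to the $s$ vertices designated by $\ins_y(\omega,p)$ if $g=1$, and by $\out_y(\omega,p)$ if $g=0$. Its leaves with index outside $T_y$ are joined to the hub.
\item The roots of $(a,v)$ and $(a,w)$ are joined whenever $vw$ is an edge of $H_a$.
\item The hub is joined to the port of $(a,v)$ whenever $a\ne a^*$ or $v=1$. For each unused label in $[n]$, we add a vertex with that label and join it to the hub.
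\end{enumerate}
Step 3 labels at most $N^{289}$ vertices, so the labels are distinct except with probability at most $1/N$. When they are distinct, we name each vertex by its label and obtain a graph $G$ on $[n]$.

This graph is connected if and only if $H_{a^*}$ is. To see this, call the root, port and pool of a gadget its core. Each core is connected. Since $T_0\ne[s]$, each child is attached to its own core or to the sink, and never to both. All cores with $a\neq a^*$ are attached to the hub. The core of $(a^*,v)$ reaches the hub exactly when $v$ reaches vertex $1$ in $H_{a^*}$.

\paragraph{First-round messages.} Fix a deterministic protocol. Let $\msg(c,S)\in\{0,1\}^\beta$ be the first message of a vertex named $c$ with neighbor set $S$. We extend all message functions arbitrarily to impossible arguments, so that messages are defined even when labels collide. We use the following notation.
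\begin{itemize}
\item $L$ lists the labels of the hub, the sink, and all roots, ports and pools.
\item $\Gamma_{a,v}$ lists the labels and states of the children of gadget $(a,v)$, and $\Gamma_a=(\Gamma_{a,v})_{v\in[N]}$.
\item $V_{a,v}$ lists the label, $\omega$, $y$ and first message of each of these children, together with the first messages of the gadget's pool. It is a function of $(L,\Gamma_{a,v})$.
\item $M_{a,v}$ is the first message of the root. It is a function of $(L,\Gamma_{a,v})$ and the neighbors of $v$ in $H_a$.
\item $\Pi$ consists of $L$ and all pairs $(V_{a,v},M_{a,v})$.
\item $W_0$ lists the first messages of the sink. It is a function of $(L,\Gamma_1,\ldots,\Gamma_R)$.
\end{itemize}
None of these variables depends on $a^*$. The pair $(\Pi,a^*)$ determines all labels, and also the neighborhoods of the hub, the ports, the leaves and the added vertices. Thus $(\Pi,a^*,W_0)$ determines the entire first-round transcript.

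\subsection{Masking lemma}\label{sec:mask}

The following definition captures the two-bit behavior described in Section~\ref{sec:overview}.

\begin{definition}
Fix $f:[n]^s\to\{0,1\}^\beta$ and $(u,P,Q)$. A \emph{switch} is a tuple $(\omega,p,q^0,q^1)$, where $p,q^0,q^1$ are pointers, such that
\[
f(\ins_y(\omega,p))=f(\out_y(\omega,q^y))\qquad\text{for }y=0,1 .
\]
We call $f$ \emph{switchable} for $(u,P,Q)$ if there is a distribution over switches under which each of $(\omega,p)$, $(\omega,q^0)$ and $(\omega,q^1)$ has distribution at most $N^{115}\nu$ pointwise.
\end{definition}

\begin{lemma}\label{lem:switch}
Every $f:[n]^s\to\{0,1\}^\beta$ is switchable for all but a $2N^{-4}$ fraction of the triples $(u,P,Q)$.
\end{lemma}

This lemma is where the threshold $\beta\le\ell^3$ is needed. We prove it in Appendix~\ref{app:switch}, and use it now to show that a gadget hides the outside edges of its root.

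\begin{lemma}\label{lem:mask}
Fix a gadget $(a,v)$ and write $V=V_{a,v}$. For $B\subseteq[N]\setminus\{v\}$, let $M^B$ be the first message of the root when $v$ has neighbor set $B$ in $H_a$. Then $(L,V,M^B)$ and $(L,V,M^\emptyset)$ are at distance $O(N^{-2})$.
\end{lemma}

\begin{proof}
Let $L_0$ consist of the port's label and the labels $u,P,Q$ of the root, pool and sink. Let $z=(z_1,\ldots,z_h)$, with $h<N$, be the labels of the roots indexed by $B$. The other labels in $L$ are independent of everything considered here, so we ignore them.

A child with label $c$ applies the function $f_c(w)=\msg(c,\{w_1,\ldots,w_s\})$ to its tuple $w$ of neighbors. Let $\Lambda$ be the set of labels $c$ such that $f_c$ is switchable for $(u,P,Q)$, and fix a witnessing distribution for each of them. The set $\Lambda$ depends only on $L_0$. By Lemma~\ref{lem:switch},
\begin{equation}\label{eq:lambda}
\E\left(1-|\Lambda|/n\right)\le2N^{-4}.
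\end{equation}

\paragraph{Marking children.} For a label in $\Lambda$, consider the following way to generate a state. Independently draw a switch, a uniform bit $g$, and a bit $y$ with $\Pr(y=1)=\rho$. Output $(\omega,p,1,y)$ if $g=1$ and $(\omega,q^y,0,y)$ if $g=0$. The resulting distribution is pointwise at most $2N^{115}\le1/\gamma$ times the true distribution of a state.

We may therefore sample each child as follows, without changing its distribution. Draw its label. If the label is in $\Lambda$, then with probability $\gamma$ \emph{mark} the child and generate its state as above. For an unmarked child, draw the state from the remaining probability mass.

Let $\Theta$ consist of the labels of all children, the marks, the states of the unmarked children and the switches of the marked ones. Let $g$ now denote the vector of $g$-bits of the marked children, and let $Y$ be the set of marked children with $y=1$. Given $(L_0,\Theta)$, the variables $g$, $Y$ and $z$ are independent. Moreover, given $(L_0,\Theta)$:
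\begin{itemize}
\item The children's part of $V$ is determined by $Y$, by the definition of a switch.
\item The pool's messages, which we call $W$, are determined by $g$. Indeed, a marked child with $g=1$ is adjacent to the pool vertices $(j,p_j)$ for $j\notin T_0$, whatever $y$ is.
\item The marked children adjacent to the root are those in $Y$ whose $g$-bit is $1$. So $M^B$ and $M^\emptyset$ are determined by $(Y,g_Y,z)$.
\end{itemize}

\paragraph{Removing the pool's messages.} Fix $(L_0,\Theta)$. The bits of $g$ are independent, and $Y$ is independent of $(g,W)$. By the chain rule,
\[
I(W;g_Y\mid Y,z)=\E_Y\sum_{j\in Y}I(W;g_j\mid g_{Y\cap[j-1]})\le\E_Y\sum_{j\in Y}I(W;g_j\mid g_{[j-1]})=\rho\, I(W;g)\le\rho k=N^{-4}.
\]
By (F1), resampling $W$ given only $(L_0,\Theta)$ changes each of the two distributions in the lemma by at most $N^{-2}$. After this change, $V$ is generated from $(L_0,\Theta,Y)$ and fresh randomness. It remains to bound the expected distance between $M^B$ and $M^\emptyset$ conditioned on $(L_0,\Theta,Y,z)$.

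\paragraph{Removing the edges of the root.} Except with probability $O(N^{-3})$, we have $z_1,\ldots,z_h\in\Lambda$ and $|Y|\ge N^7$. The first property follows from \eqref{eq:lambda} and a union bound. For the second, $|\Lambda|\ge n/2$ except with probability $4N^{-4}$, and in that case $|Y|$ is binomial with mean at least $K\gamma\rho/2=N^{11}/2$.

Condition on these two properties, on $L_0$, on the marks, on $Y$, and on the labels and states of the unmarked children. This fixes the set $S$ of labels of the port and of the unmarked children adjacent to the root. Let $c_1,\ldots,c_t$ be the labels of the children in $Y$. Every label in $\Lambda$ is marked with the same probability, so $c_1,\ldots,c_t,z_1,\ldots,z_h$ are independent and uniform in $\Lambda$. The conditional distributions of $M^B$ and $M^\emptyset$ depend on the rest of $(\Theta,z)$ only through these labels.

We add $z_1,\ldots,z_h$ to the root's neighborhood one at a time. For step $j$, fix $z_1,\ldots,z_{j-1}$ and put $c_0=z_j$. For independent uniform bits $e_0,\ldots,e_t$, let
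\[
M=\msg\big(u,\ S\cup\{z_1,\ldots,z_{j-1}\}\cup\{c_d:e_d=1\}\big).
\]
Given $e_0=0$, this is distributed as the root's message before step $j$. Given $e_0=1$, it is distributed as the message after step $j$. The pairs $(c_d,e_d)$ are independent and identically distributed, and $M$ is symmetric in them. Hence by (F2),
\[
I(M;e_0\mid c_0,\ldots,c_t)\le\frac{\beta}{t+1}\le N^{-6}.
\]
By (F1), step $j$ changes the conditional distribution of the message by at most $2N^{-3}$ in expectation. Summing over the $h<N$ steps completes the proof.
\end{proof}

\subsection{Round elimination}\label{sec:elim}

\begin{proof}[Proof of Lemma~\ref{lem:elim}]
By the minimax theorem, it suffices to give, for every distribution $\mathcal D$ over graphs $H$ on $[N]$, a protocol with the required message lengths and average error $\epsilon+O(1/N)$ under $\mathcal D$.

In the \emph{real experiment}, draw $H_1,\ldots,H_R$ independently from $\mathcal D$, draw a uniform $a^*\in[R]$, set $H=H_{a^*}$, and build $G$. This experiment is independent of the random string of the given protocol $A$. We can thus fix that string so that the event ``the labels are distinct and $A$ errs on $G$'' has probability at most $\epsilon$.

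The new protocol is given in Figure~\ref{fig:protocol}. All conditional distributions in it refer to the real experiment. If one of them is undefined, or if two labels collide, then everyone can see this and the referee answers arbitrarily.

\begin{figure}[ht]
\centering
\fbox{\parbox{0.95\textwidth}{\small
\underline{Protocol $A'$} (on input graph $H$ with vertex set $[N]$)

\medskip
\textbf{initialization} (with public randomness)
\begin{enumerate}
\item Sample $(a^*,\Pi)$ as in the real experiment, but with $H_{a^*}$ replaced by the empty graph.
\item Sample $W_0$ from its distribution given $\Pi$. This fixes a first-round transcript of $A$. If $r=1$, output the answer of $A$ on this transcript and stop.
\item For each $v\in[N]$, sample $2^\beta N^2$ independent candidates for $\Gamma_{a^*,v}$ from its distribution given $(a^*,L,V_{a^*,v})$.
\end{enumerate}
\textbf{first round} (vertex $v$)
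\begin{enumerate}\setcounter{enumi}{3}
\item Using the neighbors of $v$ in $H$, find the first candidate on which the root of $(a^*,v)$ sends $M_{a^*,v}$. If there is none, take the first candidate. Let $\Gamma_{a^*,v}$ be the chosen candidate.
\item Broadcast its index, together with the second-round message of that root in $A$.
\end{enumerate}
\textbf{later rounds and output}
\begin{enumerate}\setcounter{enumi}{5}
\item Publicly sample $(H_a,\Gamma_a)_{a\ne a^*}$ from its distribution given $(a^*,\Pi,\Gamma_{a^*},W_0)$.
\item Continue running $A$. Vertex $v$ broadcasts the messages of the root of $(a^*,v)$. Everyone computes the messages of all other vertices of $G$, from round two on. Output the answer of $A$.
\end{enumerate}}}
\caption{Simulating $r$ rounds on $G$ by $r-1$ rounds on $H$.}\label{fig:protocol}
\end{figure}

\paragraph{Cost of $A'$.} In Step 5, vertex $v$ knows the neighborhood of its root and the first-round transcript, so it can compute the root's second message. It sends $\beta+2\ell+b_2$ bits. After Step 6, every neighborhood in $G$ is public, except those of the roots of copy $a^*$. So Step 7 needs only rounds of lengths $b_3,\ldots,b_r$.

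\paragraph{Error of $A'$.} We compare the simulation with the real experiment by (F3). In both, $H\sim\mathcal D$. We then reveal the variables in the order below. Revealing $W_0$ after $\Gamma_{a^*}$ is legitimate, since Steps 3 and 4 do not use $W_0$. When $r=1$, we carry out Steps 3, 4 and 6 for the analysis only.

\emph{The pair $(a^*,\Pi)$.} Given $(H,a^*,L)$, the $N$ pairs $(V_{a^*,v},M_{a^*,v})$ are independent of each other and of the other copies. Summing Lemma~\ref{lem:mask} over $v$ shows that Step 1 contributes distance $O(1/N)$.

\emph{The gadgets $\Gamma_{a^*}$.} In the real experiment, the $\Gamma_{a^*,v}$ are independent given $(H,a^*,\Pi)$. Each has the distribution used in Step 3, conditioned on the root sending $M_{a^*,v}$. Step 4 samples exactly this distribution whenever it finds a match. Let $\pi_M$ be the probability that the root sends $M$, given $(H,a^*,L,V_{a^*,v})$, and let $t=2^\beta N^2$. With $M_{a^*,v}$ drawn as in the real experiment, the probability of no match is
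\[
\sum_M\pi_M(1-\pi_M)^t\le 2^\beta/t=N^{-2}.
\]
Summing over $v$, this step contributes at most $1/N$.

\emph{The sink's messages $W_0$.} In the real experiment, the $R$ pairs $(H_a,\Gamma_a)$ are independent given $\Pi$. The index $a^*$ is independent of these pairs, $\Pi$ and $W_0$ jointly. By (F2),
\[
I(W_0;H,\Gamma_{a^*}\mid\Pi,a^*)=\frac1R\sum_{a}I(W_0;H_a,\Gamma_a\mid\Pi)\le\frac kR=N^{-2}.
\]
By (F1), Step 2 contributes at most $1/N$.

\emph{The other copies.} Given $(a^*,\Pi,\Gamma_{a^*})$, the other copies are independent of $H$, and $W_0$ is a function of them. They remain independent of $H$ after conditioning on $W_0$. So Step 6 uses the correct conditional distribution and contributes nothing.

The two experiments are thus at distance $O(1/N)$. When their outcomes agree and the labels are distinct, $A'$ outputs the answer of $A$ on $G$, and $G$ is connected if and only if $H$ is. Hence $A'$ errs with probability at most $\epsilon+O(1/N)$.
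\end{proof}

\begin{thebibliography}{KNPWWY17}
\small
\bibitem[AGM12]{AGM12} K.~J. Ahn, S.~Guha and A.~McGregor. Analyzing graph structure via linear measurements. SODA 2012.
\bibitem[AKZ22]{AKZ22} S.~Assadi, G.~Kol and Z.~Zhang. Rounds vs communication tradeoffs for maximal independent sets. FOCS 2022.
\bibitem[ALWZ21]{ALWZ21} R.~Alweiss, S.~Lovett, K.~Wu and J.~Zhang. Improved bounds for the sunflower lemma. \emph{Annals of Mathematics}, 2021.
\bibitem[ANRW15]{ANRW15} N.~Alon, N.~Nisan, R.~Raz and O.~Weinstein. Welfare maximization with limited interaction. FOCS 2015.
\bibitem[CR04]{CR04} A.~Chakrabarti and O.~Regev. An optimal randomised cell probe lower bound for approximate nearest neighbour searching. FOCS 2004.
\bibitem[GLMWZ16]{GLMWZ16} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson and D.~Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM Journal on Computing}, 2016.
\bibitem[HJMR10]{HJMR10} P.~Harsha, R.~Jain, D.~McAllester and J.~Radhakrishnan. The communication complexity of correlation. \emph{IEEE Transactions on Information Theory}, 2010.
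\bibitem[JN17]{JN17} T.~Jurdzi\'nski and K.~Nowicki. MSF and connectivity in limited variants of the congested clique. arXiv:1703.02743, 2017.
\bibitem[JN18]{JN18} T.~Jurdzi\'nski and K.~Nowicki. MST in $O(1)$ rounds of congested clique. SODA 2018.
\bibitem[KNPWWY17]{KNPWWY17} M.~Kapralov, J.~Nelson, J.~Pachocki, Z.~Wang, D.~P. Woodruff and M.~Yahyazadeh. Optimal lower bounds for universal relation, and for samplers and finding duplicates in streams. FOCS 2017.
\bibitem[NY19]{NY19} J.~Nelson and H.~Yu. Optimal lower bounds for distributed and streaming spanning forest computation. SODA 2019.
\bibitem[PP20]{PP20} S.~Pai and S.~V. Pemmaraju. Connectivity lower bounds in broadcast congested clique. FSTTCS 2020.
\bibitem[RT26]{RT26} P.~Robinson and M.~M. Tan. Polynomial lower bounds for distributed graph sketching with tiny error: connectivity and spanning tree construction. arXiv:2609.05795, 2026.
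\bibitem[Yu21]{Yu21} H.~Yu. Tight distributed sketching lower bound for connectivity. SODA 2021.
\bibitem[Zha26]{Zha26} Z.~Zhang. Settling nondeterministic communication complexity of graph connectivity. arXiv:2610.32346, 2026.
\end{thebibliography}

\appendix
\section*{Appendix}

\section{Proof of Lemma~\ref{lem:switch}}\label{app:switch}

Fix $f:[n]^s\to\{0,1\}^\beta$. For $x\in[n]^s$ and $T\subseteq[s]$, let
\[
\phi_x(T)=\Pr_X\big(f(X)=f(x)\mid X_T=x_T\big),
\]
where $X$ is uniform in $[n]^s$. We say that $T$ is \emph{$\kappa$-flat for $x$} if
\[
\phi_x(T\cup J)\le\kappa^{|J|}\,\phi_x(T)\qquad\text{for all }J\subseteq[s]\setminus T .
\]
By Bayes' rule, this says that seeing $f(x)$ and $x_T$ raises the probability of the true value of $x_J$ by a factor of at most $\kappa^{|J|}$. It is a pointwise form of the density and spread conditions of \cite{GLMWZ16,ALWZ21}. The word \emph{flat} alone will mean $\kappa$-flat with $\kappa=N^{30}$. Write $x^{i\leftarrow u}$ for $x$ with its $i$-th entry replaced by $u$.

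We need two claims, which we prove at the end. The first is a form of the universal relation lower bound. The second is derived from it and adds control over one slot.

\begin{claim}\label{cl:flat}
For uniform $x$ and $T\sim\mu$, the set $T$ is $N^9$-flat for $x$ with probability at least $N^{-5}$.
\end{claim}

\begin{claim}\label{cl:pair}
The following holds for all but an $N^{-4}$ fraction of $u\in[n]$. For a random shape $(T,i)$ and uniform $x$, with probability at least $N^{-24}$, the set $T_0$ is flat for $x$ and the set $T_1$ is flat for $x^{i\leftarrow u}$.
\end{claim}

Given $(u,P,Q)$, define for every $y$, $\omega$ and message $M$
\begin{align*}
\alpha_y(\omega,M)&=\Pr_p\big(f(\ins_y(\omega,p))=M\text{ and $T_y$ is flat for }\ins_y(\omega,p)\big),\\
\alpha'_y(\omega,M)&=\Pr_q\big(f(\out_y(\omega,q))=M\text{ and $T_y$ is flat for }\out_y(\omega,q)\big),
\end{align*}
where the pointers are uniform. For a pair $(\omega,p)$ write $M_y=f(\ins_y(\omega,p))$. Call the pair \emph{eligible} if $T_y$ is flat for $\ins_y(\omega,p)$ for both values of $y$. Call it \emph{good} if in addition
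\begin{equation}\label{eq:good}
\alpha_y(\omega,M_y)\le8N^{90}\,\alpha'_y(\omega,M_y)\qquad\text{for }y=0,1 .
\end{equation}
We show that for uniform $(u,P,Q)$ there are usually many good pairs, and then build switches from them.

\paragraph{Many pairs are eligible.} Fix a $u$ that satisfies Claim~\ref{cl:pair}. For uniform $P$ and $(\omega,p)\sim\nu$, the tuple $\ins_0(\omega,p)$ is uniform and independent of the shape. Also $\ins_1(\omega,p)=\ins_0(\omega,p)^{i\leftarrow u}$. Hence $\E_P\nu(\text{eligible})\ge N^{-24}$. Changing one of the $sm$ entries of $P$ changes $\nu(\text{eligible})$ by at most $1/m$. By McDiarmid's inequality, $\nu(\text{eligible})\ge\frac34N^{-24}$ except with probability $\exp(-N^{-48}m/(8s))=\exp(-N^{13}/8)$.

\paragraph{Few eligible pairs fail to be good.} Fix $y$ and $\omega$, and let $u,P,Q,p$ be uniform. A \emph{completion} is an assignment of labels to the slots outside $T_y$; together with $x_{T_y}$ it forms a tuple in $[n]^s$. Let $\pi_M$ be the fraction of completions whose tuple has message $M$. Let $F_M$ be the set of those among them for whose tuple $T_y$ is flat, and let $w_M$ be the fraction of all completions that lie in $F_M$. For $z\in F_M$, $J\subseteq[s]\setminus T_y$ and a uniform completion $z'$, flatness gives
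\begin{equation}\label{eq:spread}
\Pr(z'\in F_M\mid z'_J=z_J)\le\kappa^{|J|}\pi_M .
\end{equation}
Now let $z$ be the completion occurring in $\ins_y(\omega,p)$. It is uniform and independent of $Q$. Put $\zeta=N^{-30}$. For each of the following three conditions, we show that with probability at most $\zeta$ we have $z\in F_M$ for an $M$ satisfying it.
\begin{enumerate}
\item[(a)] \emph{$w_M<\zeta\pi_M$.} The probability is the sum of $w_M$ over such $M$, which is at most $\zeta$.

\item[(b)] \emph{$\alpha'_y(\omega,M)<w_M/2$.} For fixed $M$ we have $\E_Q\alpha'_y(\omega,M)=w_M$. Among the slots outside $T_y$, two independent pointers agree on exactly the set $J$ with probability at most $m^{-|J|}$. In that case the completions they select from $Q$ are uniform, equal on $J$, and otherwise independent. The case $J=\emptyset$ contributes at most $w_M^2$ to the second moment. So by \eqref{eq:spread},
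\[
\operatorname{Var}_Q\,\alpha'_y(\omega,M)\le w_M\pi_M\big((1+\kappa/m)^s-1\big)\le2w_M\pi_M\,s\kappa/m .
\]
By Chebyshev's inequality, (b) has probability at most $8\pi_Ms\kappa/(mw_M)$. We multiply by $\Pr(z\in F_M)=w_M$ and sum over $M$, obtaining at most $8s\kappa/m\le\zeta$.

\item[(c)] \emph{$\alpha_y(\omega,M)>4\kappa\pi_M/\zeta$.} Condition on $p$ and on the value $z\in F_M$. Let $p'$ be an independent pointer. Let $J$ consist of the slots outside $T_0$ where $p'$ agrees with $p$, together with slot $i$ if $y=1$. The completion in $\ins_y(\omega,p')$ equals $z$ on $J$ and is uniform elsewhere. By \eqref{eq:spread}, the conditional expectation of $\alpha_y(\omega,M)$ is at most $\kappa(1+\kappa/m)^s\pi_M\le4\kappa\pi_M$. Markov's inequality bounds the probability of (c) by $\zeta$.
\end{enumerate}
If none of the three conditions holds, then $\alpha_y(\omega,M)/\alpha'_y(\omega,M)\le8\kappa/\zeta^2=8N^{90}$. Summing over $y$ and averaging over $\omega$, we get $\E\nu(\text{eligible but not good})\le6\zeta$. By Markov's inequality, this measure exceeds $\frac14N^{-24}$ with probability at most $24N^{-6}$.

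Altogether, $\nu(\text{good})\ge\frac12N^{-24}$ except with probability
\[
N^{-4}+\exp(-N^{13}/8)+24N^{-6}\le2N^{-4}.
\]

\paragraph{Building the switches.} Fix $(u,P,Q)$ with $\nu(\text{good})\ge\frac12N^{-24}$. Draw $(\omega,p)$ from $\nu$ conditioned on being good. For each $y$, draw $q^y$ uniformly among the pointers counted by $\alpha'_y(\omega,M_y)$. Such pointers exist by \eqref{eq:good}, since $p$ itself is counted by $\alpha_y(\omega,M_y)$. The result is a switch.

The distribution of $(\omega,p)$ is at most $2N^{24}\nu$. Now consider a value $(\omega,q)$ that $(\omega,q^y)$ takes with positive probability, and let $M=f(\out_y(\omega,q))$. It can arise only from good pairs whose pointer is counted by $\alpha_y(\omega,M)$. Writing $\nu(\omega)$ for the marginal, its probability is therefore at most
\[
2N^{24}\,\nu(\omega)\,\alpha_y(\omega,M)\cdot\frac1{m^s\,\alpha'_y(\omega,M)}\le16N^{114}\,\nu(\omega,q)\le N^{115}\,\nu(\omega,q).
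\]
So $f$ is switchable for $(u,P,Q)$. This proves Lemma~\ref{lem:switch}, given the two claims.

\bigskip

The proof of Claim~\ref{cl:flat} adapts the argument of \cite{KNPWWY17}, which alternates between extracting elements from a message and revealing random ones. As in \cite{Yu21}, several elements may be extracted at once.

\begin{proof}[Proof of Claim~\ref{cl:flat}]
Let $E_0,E_1,\ldots$ be independent samples from $\mu_1$, independent of $x$. Consider the following process on states $(\tau,T)$, started at $(0,\emptyset)$.
\begin{enumerate}
\item If $\tau\ge\ell^2$, the process \emph{overflows}.
\item Otherwise, if $T$ is $N^9$-flat for $x$, the process \emph{stops}.
\item Otherwise, let $J\subseteq[s]\setminus T$ be the first set, in a fixed order, with $\phi_x(T\cup J)>N^{9|J|}\phi_x(T)$. Move to the state
\[
\big(\tau+|J|,\ \ T\cup J\cup E_\tau\cup\cdots\cup E_{\tau+|J|-1}\big).
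\]
\end{enumerate}
The set $J$ is never empty, so the process either stops or overflows.

\emph{Overflow is unlikely.} Fix $E_0,E_1,\ldots$. A run is then described by its sequence of chosen sets $J_1,\ldots,J_h$. This sequence determines the sets $T^1,\ldots,T^h$ at which they were chosen. There are at most $(2s)^t$ sequences of total size $t$, and overflow requires $t\ge\ell^2$. For a fixed sequence and a fixed message $M$, define
\[
\Phi(x)=\prod_{j=1}^h\frac{\Pr(f(X)=M\mid X_{T^j\cup J_j}=x_{T^j\cup J_j})}{\Pr(f(X)=M\mid X_{T^j}=x_{T^j})},
\]
where a factor with denominator zero is taken to be $1$. The $j$-th factor has expectation $1$ given $x_{T^j}$, and all earlier factors are determined by $x_{T^j}$. Hence $\E_x\Phi(x)=1$. If $f(x)=M$ and the run on $x$ follows this sequence, then $\Phi(x)>N^{9t}$. By Markov's inequality and a union bound, the probability of overflow is at most
\[
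2^\beta\sum_{t\ge\ell^2}(2s/N^9)^t\le N^{\ell^2}\sum_{t\ge\ell^2}N^{-2t}\le\frac12 .
\]

\emph{No state is visited too often.} Fix $x$, a time $\tau<\ell^2$ and a set $A\subseteq[s]$. We show that the process visits $(\tau,A)$ with probability at most $N^4\mu_\tau(A)$. Put $a_j=1-2^{-j/\ell}$, and for $\sigma\le\tau$ let
\[
\psi_\sigma(T)=\Pr(T\cup E_\sigma\cup\cdots\cup E_{\tau-1}=A).
\]
For $\sigma<\tau$, this equals $a_{\tau-\sigma}^{|A\setminus T|}(1-a_{\tau-\sigma})^{s-|A|}$ if $T\subseteq A$, and $0$ otherwise. We prove by backward induction on $\sigma$ that, from the state $(\sigma,T)$, the probability of visiting $(\tau,A)$ is at most
\[
\psi_\sigma(T)\prod_{j=1}^{\tau-\sigma}a_j^{-1}.
\]
This is clear for $\sigma=\tau$. For $\sigma<\tau$, the probability is zero unless the process chooses a set $J$ with $|J|\le\tau-\sigma$. In that case, averaging the induction hypothesis over the next state bounds it by
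\[
\psi_\sigma(T\cup J)\prod_{j=1}^{\tau-\sigma-|J|}a_j^{-1}\ \le\ \psi_\sigma(T)\,a_{\tau-\sigma}^{-|J|}\prod_{j=1}^{\tau-\sigma-|J|}a_j^{-1}\ \le\ \psi_\sigma(T)\prod_{j=1}^{\tau-\sigma}a_j^{-1},
\]
where the last step uses that $a_j$ is increasing. This completes the induction. The desired bound follows because $\psi_0(\emptyset)=\mu_\tau(A)$ and
\[
\sum_{j\ge1}\ln\frac1{a_j}\le\frac{\ell}{\ln2}\int_0^\infty\ln\frac1{1-e^{-\xi}}\,d\xi=\frac{\pi^2\ell}{6\ln2}\le4\ln N .
\]

The process stops with probability at least $1/2$, and it stops only at an $N^9$-flat set and at a time $\tau<\ell^2$. Therefore
\[
\frac12\le N^4\ell^2\cdot\Pr_{x,\,T\sim\mu}(T\text{ is $N^9$-flat for }x),
\]
which gives the claim since $2\ell^2\le N$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:pair}]
Let $Z$ be the set of $u$ for which the probability in the claim is less than $N^{-24}$. Suppose that $|Z|>N^{-4}n$. Draw a uniform $x$ and $T\sim\mu$. We first discard two rare events.

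Given the time $\tau$ used to draw $T$, each slot $i$ independently satisfies ``$i\notin T$ and $x_i\in Z$'' with probability at least $N^{-5}$. Considering the two halves of $[s]$ separately, there are at least two such slots except with probability $2e^{-N/2}$.

Next, fix $i\notin T$. Given $T$, $x_T$ and $f(x)$, the conditional probability of the value taken by $x_i$ is $\frac1n\cdot\phi_x(T\cup\{i\})/\phi_x(T)$. The values for which this is below $N^{-12}/n$ have total probability at most $N^{-12}$. So except with probability $sN^{-12}=N^{-6}$, every $i\notin T$ satisfies
\[
\phi_x(T)\le N^{12}\phi_x(T\cup\{i\}).
\]
If this holds and $T$ is $N^9$-flat for $x$, then $T\cup\{i\}$ is flat for $x$. Indeed, for nonempty $J$ disjoint from $T\cup\{i\}$,
\[
\phi_x(T\cup\{i\}\cup J)\le N^{9(|J|+1)+12}\,\phi_x(T\cup\{i\})\le N^{30|J|}\,\phi_x(T\cup\{i\}).
\]

Now draw a uniform $i\in[s]$. Let $\mathcal E(T,i,x)$ be the event that $(T,i)$ is a shape, $x_i\in Z$, and both $T$ and $T\cup\{i\}$ are flat for $x$. By Claim~\ref{cl:flat} and the two estimates above,
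\[
\Pr(\mathcal E(T,i,x))\ge\frac{N^{-5}-N^{-6}-2e^{-N/2}}{s}\ge N^{-12}.
\]
Let $u\in[n]$ be uniform and independent. Given $T$, $i$ and the entries of $x$ other than $x_i$, the events $\mathcal E(T,i,x)$ and $\mathcal E(T,i,x^{i\leftarrow u})$ are independent and equally likely. By Cauchy--Schwarz, both hold with probability at least $N^{-24}$. Conditioning on $(T,i)$ being a shape can only increase this probability.

When both events hold, $u\in Z$, the set $T_0$ is flat for $x$, and the set $T_1$ is flat for $x^{i\leftarrow u}$. By the definition of $Z$, this has probability less than $N^{-24}$, a contradiction.
\end{proof}

\end{document}
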